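\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\E}{\mb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Deterministic approximate counting\\ via Fourier inversion and decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

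\begin{abstract}
We give a deterministic algorithm that approximates the distribution function of any polynomial of bounded degree in independent random variables to additive error $\eps$, in time polynomial in the input length and $1/\eps$. This is a fully polynomial approximate counting algorithm for polynomial threshold functions of every fixed degree. As a consequence, we derandomize Gurvits's additive approximation of the permanent for arbitrary complex matrices, answering a question of Aaronson and Hance. We also approximate the proportion of matchings or independent sets of a given size in a bounded degree graph that satisfy a bounded number of knapsack constraints.

Our results extend the Fourier inversion framework of Jain, Perkins, Sah, and Sawhney to statistics that satisfy no local central limit theorem. The main ingredient is an algorithm for the characteristic function of a polynomial at an arbitrary frequency. It combines a compression technique of Yin and Zhang with the decoupling inequality, and it needs no zero-free region.
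\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many counting problems ask how often a statistic takes a prescribed value: how many matchings have $k$ edges, how many cuts have weight at least $t$, how many induced subgraphs have $m$ edges. When the underlying objects can be sampled, $O(\eps^{-2})$ samples estimate the relevant proportion to within $\eps$. A basic question in approximate counting is whether the same accuracy can be reached without randomness, in time polynomial in $1/\eps$.

Jain, Perkins, Sah, and Sawhney~\cite{JPSS} answered this question for the size of a matching or an independent set in a graph of bounded degree. A local central limit theorem (LCLT) estimates the probability of each size, but only up to its own error term. They obtained an FPTAS by turning the proof of the LCLT into an algorithm. The probability is an integral of the characteristic function; the low frequencies are computed by Barvinok's method, and the high frequencies are negligible. This uses three features of the statistic. It is linear, it takes polynomially many values, and at every frequency its characteristic function is either tiny or governed by a zero-free region. All three can fail for a quadratic polynomial, even in independent fair bits. Our first main result shows that for independent variables none of them is needed.

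Throughout, all numerical inputs are rational and written in binary, and $L$ denotes the length of the input.

\begin{theorem}\label{thm:ptf}
There is a deterministic algorithm which, on input independent finitely supported random variables $X_1,\dots,X_n$, real polynomials $Q_1,\dots,Q_r$ of degree at most $d$, and $\eps\in(0,1/2)$, outputs an $\eps$-additive approximation to
\[\mb{P}[Q_1(X)\ge 0,\dots,Q_r(X)\ge 0]\]
in time $(L/\eps)^{r2^{O(d)}}$.
\end{theorem}

The coefficients may be exponentially large, and point probabilities $\mb{P}[Q(X)=t]$ are included by taking $r=2$. Additive error is the appropriate notion here, since for $d=2$ any relative approximation would solve \textsc{Max-Cut}.

For $r=1$ and uniformly random bits, this is the approximate counting problem for polynomial threshold functions. In degree one it is counting knapsack solutions, for which Gopalan, Klivans, Meka, \v{S}tefankovi\v{c}, Vempala, and Vigoda~\cite{GKMSVV} gave an FPTAS. In degree $d$, the pseudorandom generator of Meka and Zuckerman~\cite{MZ} gives running time $n^{(1/\eps)^{O(d)}}$. De, Diakonikolas, and Servedio~\cite{DDS} achieved $\operatorname{poly}(n)\cdot 2^{\operatorname{poly}(1/\eps)}$ for $d=2$, and De and Servedio~\cite{DS} achieved $O_{d,\eps}(1)\cdot n^{O(d)}$ in general. The last two algorithms rest on central limit theorems. The generators of Kane and Rao~\cite{KR} and of Servedio and Tan~\cite{ST} do better for small $\eps$, but they also give superpolynomial running times when $\eps=1/n$. To our knowledge, a running time polynomial in both $n$ and $1/\eps$ was not known for any $d\ge 2$.

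We next turn to perfect matchings with complex edge weights. If $A\in\mb{C}^{n\times n}$ has operator norm $\|A\|\le1$, then $|\per A|\le 1$, and Gurvits~\cite{Gur} gave a randomized algorithm that approximates $\per A$ to additive error $\eps$ in time $O(n^2/\eps^2)$. Permanents of this kind are the transition amplitudes of linear optical networks. Aaronson and Hance~\cite{AH} derandomized the algorithm for matrices with nonnegative entries and asked whether this is possible for all complex matrices. We show that it is.

\begin{theorem}\label{thm:permanent}
There is a deterministic algorithm which, on input $A\in\mb{C}^{n\times n}$ with $\|A\|\le 1$ and $\eps\in(0,1/2)$, outputs an $\eps$-additive approximation to $\per A$ in time $(L/\eps)^{O(1)}$.
\end{theorem}

Our third result returns to the setting of~\cite{JPSS}. Let $m^*(G)$ be the matching number of $G$, and let
\[\lam_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta},\qquad \alpha_c(\Delta)=\frac{\lam_c(\Delta)}{1+(\Delta+1)\lam_c(\Delta)}.\]
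Davies and Perkins~\cite{DP} showed that $\alpha_c(\Delta)$ is the density above which counting independent sets of a given size becomes hard. For weights $w$ on a set, we write $w(I)=\sum_{v\in I}w(v)$.

\begin{theorem}\label{thm:gibbs}
Let $\Delta\ge3$, $\delta\in(0,1)$, and $r\ge1$. There is a deterministic algorithm which, on input a graph $G=(V,E)$ on $n$ vertices of maximum degree at most $\Delta$, an integer $1\le k\le(1-\delta)\alpha_c(\Delta)n$, weights $w_1,\dots,w_r\colon V\to\mb{Z}$, integers $t_1,\dots,t_r$, and $\eps\in(0,1/2)$, outputs an $\eps$-additive approximation to
\[\mb{P}[w_1(I)\ge t_1,\dots,w_r(I)\ge t_r],\]
where $I$ is a uniformly random independent set of size $k$. The running time is $(L/\eps)^{O_{\Delta,\delta,r}(1)}$.

The same holds for edge weights and a uniformly random matching of size $k$, for all $1\le k\le(1-\delta)m^*(G)$.
\end{theorem}

Together with the FPTAS of~\cite{JPSS}, this counts the independent sets or matchings in question with relative error $\eps$ whenever they form an inverse polynomial fraction of all those of size $k$.

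All three theorems are additive, and they do not settle the two main relative-error questions about matchings. For the total number of matchings in graphs of unbounded degree, the best deterministic algorithm takes quasi-polynomial time~\cite{YZ}. For perfect matchings an FPRAS is now known in all graphs~\cite{OAI}, but deterministic polynomial-time algorithms reach only a factor $e^{o(n)}$, even in bipartite graphs~\cite{KLM}. We have also not been able to prove the following common extension of Theorems~\ref{thm:ptf} and~\ref{thm:gibbs}.

\begin{conjecture}
Theorem~\ref{thm:gibbs} remains true when $w_1,\dots,w_r$ are replaced by polynomials of bounded degree in the indicator vector of $I$.
\end{conjecture}

\subsection{Characteristic functions and decoupling}\label{sub:method}

Let $X_1,\dots,X_n$ be independent, with $X_i$ taking values in a finite set $\Omega_i$. A \emph{product of order $d$} is a function $F=f_1\cdots f_m$ on $\Omega_1\times\dots\times\Omega_n$ in which each factor $f_j$ is complex valued, satisfies $|f_j|\le1$, and depends on at most $d$ coordinates. The factors are given as tables of values. The main example is $e^{itQ}$ for a real polynomial $Q$ of degree $d$, with one factor for each monomial. The key step in the proof of Theorem~\ref{thm:ptf} is the following.

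\begin{theorem}\label{thm:product}
There is a deterministic algorithm which, on input the laws of $X_1,\dots,X_n$, a product $F$ of order $d$, and $\eps\in(0,1/2)$, outputs an $\eps$-additive approximation to $\E F(X)$ in time $(L/\eps)^{2^{O(d)}}$.
\end{theorem}

In proofs of local limit theorems for polynomial statistics~\cite{Ber,SS,KSSS}, such expectations are bounded by \emph{decoupling}~\cite{CTV}, a form of Weyl differencing. Split the variables into two groups $U$ and $V$, and let $F'$ be the product of the factors that involve $V$. By the Cauchy--Schwarz inequality,
\[|\E F(U,V)|^2\le \E\big[F'(U,V)\overline{F'(U,V')}\big],\]
where $V'$ is an independent copy of $V$. Once $V$ and $V'$ are fixed, the right-hand side involves a product of order $d-1$ in $U$. The same step underlies lower bounds for multiparty communication~\cite{BNS} and Viola's generator for polynomials over $\mb{F}_2$~\cite{Vio}.

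This inequality is too lossy to compute $\E F$, so we apply it to the error of an approximation. Two distributions for $V$ give nearly the same value of $\E F$ if they give nearly the same average of the functions $F'(\cdot,v)$ in $L^2$. An average of unit vectors in a Hilbert space can be approximated by an average of a few of them, and a greedy algorithm finds these from the inner products alone. Here the inner products are expectations of products of order $d-1$, so they can be approximated recursively. We move the variables from $U$ to $V$ one at a time and thin out the list of values of $V$ after each move.

The idea of storing a function as a short average and compressing it greedily in $L^2$ after each step of a backward recursion is due to Yin and Zhang~\cite{YZ}, who used it for spin systems on graphs of unbounded degree. Their inner products factor and are computed exactly. Their argument in effect gives the case $d=2$ of Theorem~\ref{thm:product}, although they do not state it. What we add is the recursion on the order.

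To pass from Theorem~\ref{thm:product} to Theorem~\ref{thm:ptf} we use Fourier inversion, as in~\cite{JPSS} and in the work of Gopalan, Kane, and Meka~\cite{GKM} on linear forms. With exponentially large coefficients there are exponentially many frequencies, and none can be discarded in advance. However, the Fourier coefficients of an interval have logarithmic $\ell^1$ norm and vary slowly. This lets us treat the binary digits of the frequency as independent random variables and compress them in the same way. The outcome, Proposition~\ref{prop:inversion}, is that for any integer-valued random variable the distribution function is as easy to approximate as the characteristic function. Theorem~\ref{thm:gibbs} uses this reduction as well.

For Theorem~\ref{thm:permanent}, we first show that $|\per A|<\eps$ unless $A$ is within Frobenius distance $O(\sqrt{\log(1/\eps)})$ of a permutation matrix with unimodular entries. In the remaining case we write $\per A$, up to a small error, as the expectation of a polynomially bounded function of three cubic statistics.

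\subsection{Additional results}

A lower bound on a point probability turns Theorem~\ref{thm:ptf} into an FPTAS with relative error. As an example, call a graph on $n$ vertices \emph{$C$-Ramsey} if it has no clique or independent set of size $C\log_2 n$. Kwan, Sah, Sauermann, and Sawhney~\cite{KSSS} determined the order of the central point probabilities for the number of edges in a random induced subgraph of such a graph. This statistic need not satisfy an LCLT.

\begin{corollary}\label{cor:ramsey}
Fix $C,A>0$. There is an FPTAS for the number of vertex subsets of a $C$-Ramsey graph $G$ on $n$ vertices that induce exactly $t$ edges, for all integers $t$ with $|t-|E(G)|/4|\le An^{3/2}$.
\end{corollary}

We can also derandomize the algorithm that returns the best of many random assignments. For \textsc{Max-Cut}, Alon, Gutin, and Krivelevich~\cite{AGK} gave a deterministic algorithm whose output is at least as good as a constant fraction of all cuts. We raise this fraction to $1-n^{-C}$ for any fixed $C$.

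\begin{corollary}\label{cor:search}
Fix $d$. There is a deterministic algorithm which, on input a polynomial $Q$ of degree at most $d$ and $\eps\in(0,1/2)$, finds $x\in\{0,1\}^n$ such that $Q(y)>Q(x)$ for at most $\eps2^n$ points $y\in\{0,1\}^n$. The running time is $(L/\eps)^{O_d(1)}$.
\end{corollary}

\subsection{Outline}

Section~\ref{sec:prelims} collects a sparsification lemma, some standard probabilistic inequalities, and the facts about the hard-core model that we need. In Section~\ref{sec:product} we prove Theorem~\ref{thm:product}. In Section~\ref{sec:inversion} we carry out the Fourier inversion and prove Theorem~\ref{thm:ptf} and the two corollaries. Theorem~\ref{thm:permanent} is proved in Section~\ref{sec:permanent}, and Theorem~\ref{thm:gibbs} in Section~\ref{sec:gibbs}. We make no attempt to optimize exponents.

\subsection{Notation}

We write $e(t)=e^{2\pi it}$ and $X_{\le t}=(X_1,\dots,X_t)$. For a random vector $Y\in\mb{Z}^r$ we let $\varphi_Y(\theta)=\E\,e(\theta\cdot Y)$. We call $z'$ an \emph{$\eta$-additive} approximation to $z$ if $|z'-z|\le\eta$, and an \emph{$\eta$-relative} approximation if $|z'-z|\le\eta|z|$. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm. For a random variable, $\|\cdot\|_p$ is the $L^p$ norm. Running times count bit operations. Numbers such as $e(t)$ are computed to polynomially many bits.

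\section{Preliminaries}\label{sec:prelims}

The following is the greedy form of Maurey's lemma~\cite{Pis}. A version with exact inner products is the compression routine of~\cite{YZ}. We need to allow approximate inner products, so we include the proof.

\begin{lemma}\label{lem:maurey}
Let $v_1,\dots,v_N$ be vectors of norm at most $1$ in a complex Hilbert space, let $p_1,\dots,p_N\ge0$ sum to $1$, and let $v=\sum_jp_jv_j$. Given $M\ge1$, the weights $p_j$, and $(1/M)$-additive approximations to all the inner products $\langle v_i,v_j\rangle$, one can find indices $i_1,\dots,i_M$ with
\[\bigg\|\frac1M\sum_{s=1}^Mv_{i_s}-v\bigg\|\le\frac4{\sqrt M}\]
deterministically, in time polynomial in $M$ and the length of the data.
\end{lemma}

\begin{proof}
Let $R_s=\sum_{u\le s}(v_{i_u}-v)$, and suppose that $i_1,\dots,i_{s-1}$ have been chosen. Then $R_{s-1}$ is an explicit combination of the $v_j$ whose coefficients have total absolute value at most $2M$. We can therefore compute each $a_i=\Re\langle R_{s-1},v_i\rangle$ to within $2$. Let $i_s$ minimize the computed value. Then
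\[a_{i_s}\le 4+\min_ja_j\le 4+\sum_jp_ja_j=4+\Re\langle R_{s-1},v\rangle,\]
so that
\[\|R_s\|^2=\|R_{s-1}\|^2+2\Re\langle R_{s-1},v_{i_s}-v\rangle+\|v_{i_s}-v\|^2\le\|R_{s-1}\|^2+12.\]
Hence $\|R_M\|\le4\sqrt M$.
\end{proof}

In Section~\ref{sec:permanent} we use the following standard inequalities.

\begin{theorem}[\cite{BLM,OD,RV}]\label{thm:standard}
The following hold.
\begin{enumerate}
\item[(a)] If $g$ is a real $K$-Lipschitz function of a standard Gaussian vector, then $\Var g\le K^2$ and $\mb{P}[g\le\E g-t]\le e^{-t^2/(2K^2)}$ for $t\ge0$.
\item[(b)] (Bonami) If $V$ is a real polynomial of degree at most $2$ in independent uniform signs, then $\E V^4\le81(\E V^2)^2$.
\item[(c)] (Hanson--Wright) There is an absolute constant $c>0$ such that if $x$ is uniform on $\{\pm1\}^n$ and $M\in\mb{C}^{n\times n}$, then
\[\mb{P}[|x^TMx-\tr M|>t]\le4\exp\big(-c\min(t^2/\|M\|_F^2,\,t/\|M\|)\big).\]
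\item[(d)] (Hoeffding) If $\xi$ is a sum of independent real variables lying in intervals of lengths $\ell_1,\dots,\ell_n$, then $\E e^{s(\xi-\E\xi)}\le\exp(s^2\sum_i\ell_i^2/8)$ and $\mb{P}[|\xi-\E\xi|>t]\le2\exp(-2t^2/\sum_i\ell_i^2)$.
\end{enumerate}
\end{theorem}

The rest of this section is needed only for Theorem~\ref{thm:gibbs}. For a graph $H$ and activities $z\in\mb{C}^{V(H)}$, let $Z_H(z)=\sum_I\prod_{v\in I}z_v$, where the sum is over independent sets. The hard-core model at fugacity $\lam>0$ gives $I$ probability $\lam^{|I|}/Z_H(\lam)$, and we denote it by $\mb{P}_\lam$. Fix $\Delta\ge3$. We call a pair $(\mathcal H,\Lambda)$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $\mathcal H$ is the class of graphs of maximum degree at most $\Delta$, and $0<\Lambda<\lam_c(\Delta)$;
\item $\mathcal H$ is the class of line graphs of such graphs, and $0<\Lambda<\infty$.
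\end{itemize}
Both classes have bounded degree and are closed under taking induced subgraphs.

\begin{theorem}\label{thm:zerofree}
For every admissible $(\mathcal H,\Lambda)$ there is $\rho>0$ such that $Z_H(z)\ne0$ whenever $H\in\mathcal H$, $s\in[0,\Lambda]$, and $|z_v-s|\le\rho$ for all $v$.
\end{theorem}

\begin{proof}
In the first case, the statement for each fixed $s\in(0,\lam_c(\Delta))$ is the multivariate form of the theorem of Peters and Regts~\cite{PR19}, and the statement for $s=0$ is the Shearer--Scott--Sokal bound~\cite{ScS}. Compactness gives a single $\rho$.

In the second case, let $M_G$ be the matching polynomial of $G$ with edge activities $z_e$. Then
\[\frac{M_G}{M_{G-v}}=1+w,\qquad w=\sum_{u\sim v}z_{uv}\frac{M_{G-v-u}}{M_{G-v}}.\]
If all $|z_e|\le1/(4\Delta)$, induction on the number of vertices gives $M_G\ne0$ and $|M_{G-v}/M_G|\le2$. Suppose instead that all $|z_e|\le\Lambda+1$ and $|\arg z_e|\le\gamma:=1/(2\Delta(\Lambda+1))$. We claim that $M_G\ne0$, and that $M_{G-v}/M_G$ has modulus at most $1$ and argument at most $\pi/4$ in absolute value. By induction, $|w|\le\Delta(\Lambda+1)$ and $w$ lies in the sector $|\arg w|\le\pi/4+\gamma$. Thus $\Re w\ge0$ and $|\Im w|-\Re w\le\sqrt2\gamma|w|\le1$, which proves the claim. These two cases give the theorem with $\rho=(\sin\gamma)/(8\Delta)$.
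\end{proof}

Barvinok's method turns this into an algorithm.

\begin{theorem}[\cite{Bar,PR17}]\label{thm:barvinok}
Let $(\mathcal H,\Lambda)$ and $\rho$ be as in Theorem~\ref{thm:zerofree}. There is a deterministic algorithm which, on input $H\in\mathcal H$ on $n$ vertices, $\eta\in(0,1)$, and activities with $|z_v-s|\le\rho/2$ for all $v$ and some $s\in[0,\Lambda]$, outputs an $\eta$-relative approximation to $Z_H(z)$ in time $(n/\eta)^{O_{\Delta,\Lambda}(1)}$.
\end{theorem}

Indeed, the polynomial $t\mapsto Z_H(tz)$ has no zeros within distance $\rho/(2\Lambda+2\rho)$ of $[0,1]$. By~\cite[Section~2.2]{Bar}, it therefore suffices to compute the first $O_{\Delta,\Lambda}(\log(n/\eta))$ Taylor coefficients of its logarithm. As in~\cite{PR17}, the $j$th coefficient is a sum over connected vertex sets of size at most $j$ and can be computed in time $n^{O(1)}\Delta^{O(j)}$.

Finally, we record a consequence of the choice of fugacity and the LCLT in~\cite{JPSS}.

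\begin{theorem}[{\cite[Theorem~3.1 and Lemmas~3.2 and~4.1]{JPSS}}]\label{thm:jpss}
Let $\Delta$, $\delta$, $G$, and $k$ be as in Theorem~\ref{thm:gibbs}. Let $H=G$ for independent sets, and let $H$ be the line graph of $G$ for matchings. There are $k_0$, $c>0$, and an admissible $(\mathcal H,\Lambda)$ with $H\in\mathcal H$, all depending only on $\Delta$ and $\delta$, such that the following holds. If $k\ge k_0$, then one can find a rational $\lam\in(0,\Lambda]$ with $\mb{P}_\lam[|I|=k]\ge c/\sqrt n$ deterministically in time $n^{O_{\Delta,\delta}(1)}$.
\end{theorem}

\section{Proof of the decoupling theorem}\label{sec:product}

We isolate the elimination of variables in a lemma, since we will use it twice. The extra variable $W$ is not needed for Theorem~\ref{thm:product}, but it will be needed in the next section.

Let $W,X_1,\dots,X_n$ be independent and finitely supported, with $X_t\in\Omega_t$ and $|\Omega_t|\le q$. For $1\le t\le n$, let $H_t(w,x_1,\dots,x_t)$ be a complex function with $|H_t|\le1$. For $0\le t\le n$, set
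\[F_t(w,x)=\prod_{s>t}H_s(w,x_1,\dots,x_s),\qquad \Omega_{>t}=\Omega_{t+1}\times\dots\times\Omega_n.\]
Each $\tau\in\Omega_{>t}$ defines a random variable $f_{t,\tau}=F_t(W,X_{\le t},\tau)$ with $|f_{t,\tau}|\le1$. Let
\[\Gamma_t(\tau,\tau')=\E\big[f_{t,\tau}\overline{f_{t,\tau'}}\big].\]

\begin{lemma}\label{lem:eliminate}
Suppose we are given $M\ge1$, the laws of $X_1,\dots,X_n$, and an oracle that returns $(1/M)$-additive approximations to $\Gamma_t(\tau,\tau')$ for $0\le t<n$. Then we can find $\tau^1,\dots,\tau^M\in\Omega_{>0}$ such that
\[\bigg\|\frac1M\sum_{j=1}^MF_0(W,\tau^j)-\E[F_0(W,X)\mid W]\bigg\|_2\le\frac{4n}{\sqrt M}.\]
The algorithm is deterministic. It makes at most $n(qM)^2$ oracle calls, and otherwise runs in time polynomial in $M$ and the length of the data.
\end{lemma}

\begin{proof}
Let $G_t=\E[F_t(W,X)\mid W,X_{\le t}]$. For $t=n,n-1,\dots,0$ we construct a list $T_t$ of $M$ elements of $\Omega_{>t}$ such that
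\begin{equation}\label{eq:invariant}
\widehat G_t:=\frac1M\sum_{\tau\in T_t}f_{t,\tau}\quad\text{satisfies}\quad\|\widehat G_t-G_t\|_2\le\frac{4(n-t)}{\sqrt M}.
\end{equation}
The list $T_0$ is the output. We let $T_n$ consist of $M$ copies of the empty string, so that $\widehat G_n=G_n=1$.

Suppose $T_t$ has been constructed for some $t\ge1$, and consider the linear operator
\[K_tg=\E[H_t(W,X_{\le t})\,g\mid W,X_{\le t-1}].\]
Since $|H_t|\le1$, it is a contraction on $L^2$. Since $F_{t-1}=H_tF_t$, we have $K_tG_t=G_{t-1}$. Moreover, $X_t$ is independent of $(W,X_{\le t-1})$, so
\[K_t\widehat G_t=\sum_{a\in\Omega_t}\sum_{\tau\in T_t}\frac{\mb{P}[X_t=a]}{M}\,f_{t-1,(a,\tau)}.\]
This is a convex combination of at most $qM$ vectors in the unit ball of $L^2$, and their inner products are values of $\Gamma_{t-1}$. With $(qM)^2$ oracle calls, Lemma~\ref{lem:maurey} gives a list $T_{t-1}$ for which $\|\widehat G_{t-1}-K_t\widehat G_t\|_2\le4/\sqrt M$. Therefore
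\[\|\widehat G_{t-1}-G_{t-1}\|_2\le\frac4{\sqrt M}+\|K_t(\widehat G_t-G_t)\|_2\le\frac4{\sqrt M}+\|\widehat G_t-G_t\|_2,\]
which gives \eqref{eq:invariant} for $t-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We use induction on $d$. If $d=0$, then $F$ is a constant and we compute it directly.

Let $d\ge1$. Let $H_0$ be the product of the factors of $F$ that involve no variable. For $t\ge1$, let $H_t$ be the product of the factors whose variable of largest index is $x_t$. Take $W$ to be constant, so that $F=H_0F_0$.

Every factor of $F_t$ involves a variable of index greater than $t$. Once those variables are fixed, the factor depends on at most $d-1$ of $x_1,\dots,x_t$. Hence, for any $\tau,\tau'\in\Omega_{>t}$, the function
\[(x_1,\dots,x_t)\longmapsto F_t(x_1,\dots,x_t,\tau)\,\overline{F_t(x_1,\dots,x_t,\tau')}\]
is a product of order $d-1$. Its tables are restrictions of the tables of $F$ or of their complex conjugates, so its description has length $O(L)$. Its expectation is $\Gamma_t(\tau,\tau')$. The algorithm for order $d-1$ can thus serve as the oracle in Lemma~\ref{lem:eliminate}.

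Apply that lemma with $M=\lceil64n^2/\eps^2\rceil$. Since $|H_0|\le1$, we obtain points $\tau^1,\dots,\tau^M$ with
\[\bigg|\frac1M\sum_{j=1}^MF(\tau^j)-\E F(X)\bigg|\le\frac\eps2.\]
We evaluate this average and round it to within $\eps/2$, using $O(\log(1/\eps))$ bits.

For the running time, let $P=L/\eps\ge2$. There is an absolute constant $C\ge2$ such that the algorithm makes at most $P^C$ recursive calls, the corresponding ratio in each call is at most $P^C$, and the remaining work takes time $O(P^C)$. The running time thus satisfies $T_d(P)\le P^C\,T_{d-1}(P^C)+O(P^C)$, and so $T_d(P)\le P^{2^{O(d)}}$.
\end{proof}

\section{Polynomial statistics}\label{sec:inversion}

\subsection{Fourier inversion with exponentially many frequencies}

Let $B\ge2$ and $N=2^B$. We say that a random vector $\Theta$ is a \emph{binary frequency of length $m$} if
\[\Theta=\theta_0+U_1\theta_1+\dots+U_m\theta_m,\]
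where the $\theta_i$ are fixed vectors with entries in $N^{-1}\mb{Z}$ and the $U_i$ are independent and uniform on $\{0,1\}$. We first write the indicator of a half-line in terms of a few binary frequencies.

\begin{lemma}\label{lem:halfline}
Let $K$ be a power of $2$. There are at most $2BK$ pairs $(\gamma_\alpha,\Theta_\alpha)$, where $\gamma_\alpha\in\mb{C}$ and $\Theta_\alpha$ is a scalar binary frequency of length at most $B$, such that $\sum_\alpha|\gamma_\alpha|\le B$ and
\[\bigg|\one[y\ge0]-\sum_\alpha\gamma_\alpha\,\E\,e(\Theta_\alpha y)\bigg|\le\frac BK\qquad\text{for all integers }|y|<N/2.\]
The pairs can be listed in time polynomial in $B$ and $K$.
\end{lemma}

\begin{proof}
The Fourier expansion of the indicator of $\{0,\dots,N/2-1\}$ in $\mb{Z}/N\mb{Z}$ gives, for $|y|<N/2$,
\[\one[y\ge0]=\frac12+\sum_{\substack{a\text{ odd}\\|a|<N/2}}c(a)\,e(ay/N),\qquad c(a)=\frac2{N(1-e(-a/N))}.\]
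For real $a$ with $0<|a|\le N/2$ we have $|1-e(-a/N)|\ge4|a|/N$. Hence $|c(a)|\le1/(2|a|)$ and $|c'(a)|\le1/a^2$.

Fix $0\le j\le B-2$ and a sign. The odd integers $a$ of that sign with $2^j\le|a|<2^{j+1}$ form an arithmetic progression with $\max(1,2^{j-1})$ terms. If there are at most $K$ terms, split the progression into singletons. Otherwise split it into $K$ consecutive blocks of equal size. In both cases the size of each block $\alpha$ is a power of $2$, so if $a$ is uniform on $\alpha$, then $\Theta_\alpha=a/N$ is a binary frequency of length at most $B$. Let $\gamma_\alpha=|\alpha|\,c(a_\alpha)$, where $a_\alpha$ is the first element of the block. The constant term contributes one more pair, $(1/2,0)$.

Each block has diameter less than $2^j/K$, so replacing $c(a)$ by $c(a_\alpha)$ changes a coefficient by at most $2^{-j}/K$. Singleton blocks cause no change. The total change for a given $j$ and sign is therefore at most $1/(2K)$. The corresponding $|\gamma_\alpha|$ sum to at most $1/2$. Summing over the $2(B-1)$ choices of $j$ and sign gives the stated bounds.
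\end{proof}

\begin{proposition}\label{prop:inversion}
Let $Y\in\mb{Z}^r$ be a random vector with $|Y_j|<N/2$ for all $j$, and let $\eps\in(0,1/2)$. Suppose we have an oracle which, given $\theta\in(N^{-1}\mb{Z})^r$ and $\eta>0$, returns an $\eta$-additive approximation to $\varphi_Y(\theta)$. Then we can deterministically compute an $\eps$-additive approximation to $\mb{P}[Y_1\ge0,\dots,Y_r\ge0]$ in time $(rB/\eps)^{O(r)}$, using oracle calls with $\eta\ge(\eps/rB)^{O(r)}$.
\end{proposition}

\begin{proof}
Let $K$ be the least power of $2$ that is at least $8rB/\eps$. Apply Lemma~\ref{lem:halfline} to each coordinate of $Y$, and multiply the $r$ approximations. The pointwise error is at most $(1+B/K)^r-1\le\eps/4$. Taking expectations, the desired probability is within $\eps/4$ of a sum of at most $(2BK)^r$ terms of the form
\[\gamma\,\E\,e(\Theta\cdot Y).\]
Here $\Theta$ is a binary frequency of length $m\le rB$ that is independent of $Y$, and the coefficients $\gamma$ have total absolute value at most $B^r$. It suffices to approximate each of these expectations to within $\eta_0=\eps/(2B^r)$. This leaves $\eps/4$ for the rounding of the coefficients.

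Fix one term and write $\Theta=\theta_0+\sum_{t\le m}U_t\theta_t$. We apply Lemma~\ref{lem:eliminate} with $W=Y$, $X_t=U_t$, and $H_t=e(U_t\theta_t\cdot Y)$. The inner products are
\[\Gamma_t(\tau,\tau')=\varphi_Y\Big(\sum_{s>t}(\tau_s-\tau'_s)\theta_s\Big),\]
so the oracle supplies them. With $M=\lceil(8rB/\eta_0)^2\rceil$, we obtain $\tau^1,\dots,\tau^M\in\{0,1\}^m$ such that the average of the functions $e(\sum_t\tau^j_t\theta_t\cdot Y)$ is within $\eta_0/2$ in $L^2$ of $\E[e((\Theta-\theta_0)\cdot Y)\mid Y]$. Multiplying by $e(\theta_0\cdot Y)$ and taking expectations gives
\[\bigg|\frac1M\sum_{j=1}^M\varphi_Y\Big(\theta_0+\sum_{t\le m}\tau^j_t\theta_t\Big)-\E\,e(\Theta\cdot Y)\bigg|\le\frac{\eta_0}2.\]
A further $M$ oracle calls with accuracy $\eta_0/2$ complete the computation.
\end{proof}

\subsection{Finishing the proof}

A \emph{sum of order $d$} is a sum of rational-valued functions, each of which depends on at most $d$ coordinates and is given by a table. We prove Theorem~\ref{thm:ptf} in this slightly greater generality.

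\begin{theorem}\label{thm:sums}
Theorem~\ref{thm:ptf} holds when the $X_i$ take values in arbitrary finite sets and $Q_1,\dots,Q_r$ are sums of order $d$. Any of the inequalities may be replaced by a strict one.
\end{theorem}

\begin{proof}
After clearing denominators, we may assume that all table entries are integers and that $|Q_j|<2^{B-1}-1$ for some $B=O(L)$. A strict inequality $Q_j>0$ then becomes $Q_j-1\ge0$. Let $Y=(Q_1(X),\dots,Q_r(X))$.

For any $\theta$, the function $x\mapsto e(\sum_j\theta_jQ_j(x))$ is a product of order $d$ with $m\le L$ factors, one for each summand. Replace each table entry by a point of the closed unit disc with rational coordinates that lies within $\eta/(2m)$ of it. This changes the product by at most $\eta/2$. By Theorem~\ref{thm:product}, we can therefore approximate $\varphi_Y(\theta)$ to within $\eta$ in time $(L/\eta)^{2^{O(d)}}$. Proposition~\ref{prop:inversion} now gives the result.
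\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptf}]
Each monomial depends on at most $d$ variables. Tabulating the monomials turns the input into an instance of Theorem~\ref{thm:sums} of length $L^{O(d)}$.
\end{proof}

For the permanent we will need Lipschitz test functions in place of indicators.

\begin{corollary}\label{cor:lipschitz}
Fix $d$ and $r$. Let $\Phi\colon\mb{R}^r\to\mb{C}$ be computable in polynomial time, and let $\Xi\ge1$ be given. Suppose that $\Phi$ is $\Xi$-Lipschitz, satisfies $|\Phi|\le\Xi$, and vanishes outside $[-\Xi,\Xi]^r$. If $Q_1,\dots,Q_r$ are sums of order $d$, then an $\eps$-additive approximation to $\E\,\Phi(Q_1(X),\dots,Q_r(X))$ can be computed deterministically in time $(L\Xi/\eps)^{O_{d,r}(1)}$.
\end{corollary}

\begin{proof}
Cover $[-\Xi,\Xi]^r$ by $J=(\Xi/\eps)^{O_r(1)}$ disjoint half-open cubes of diameter at most $\eps/(2\Xi)$. On each cube, $\Phi$ is constant up to an error of $\eps/2$. Membership of $(Q_1,\dots,Q_r)$ in a cube is a conjunction of $2r$ inequalities between sums of order $d$. By Theorem~\ref{thm:sums}, we can approximate the probability of each cube to within $\eps/(4\Xi J)$.
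\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
Let $U$ be a uniformly random vertex subset. By~\cite[Theorem~1.2]{KSSS}, there is $\kappa=\kappa(C,A)>0$ such that $U$ induces exactly $t$ edges with probability at least $\kappa n^{-3/2}$, provided that $n$ is sufficiently large in terms of $C$ and $A$. For smaller $n$ we enumerate all subsets. The number of induced edges is a quadratic polynomial in the indicator vector of $U$, so we may apply Theorem~\ref{thm:ptf} with $d=r=2$ and accuracy $\eps\kappa n^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:search}]
We may assume that $Q$ has integer coefficients. Let $X$ be uniform on $\{0,1\}^n$, and let $a(t)$ be the $(\eps/4)$-additive approximation to $\mb{P}[Q(X)\ge t]$ given by Theorem~\ref{thm:ptf}. Binary search finds an integer $t$ with $a(t)\ge\eps/2>a(t+1)$. Then $\mb{P}[Q(X)\ge t]\ge\eps/4$ and $\mb{P}[Q(X)>t]\le\eps$.

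Now fix the coordinates one at a time. At each step, estimate the conditional probability of the event $Q(X)\ge t$ under both choices to within $\eps/(10n)$, and make the choice with the larger estimate. Each step lowers the conditional probability by at most $\eps/(5n)$. It is therefore still positive at the end, and the resulting point $x$ has $Q(x)\ge t$.
\end{proof}

\section{The permanent}\label{sec:permanent}

Gurvits's algorithm is based on the following identity, which is also known as Glynn's formula~\cite{Gly}. If $x_1,\dots,x_n$ are independent with $|x_i|=1$ and $\E x_i=0$, then
\begin{equation}\label{eq:glynn}
\per A=\E\prod_{i=1}^n\overline{x_i}\,(Ax)_i.
\end{equation}
To see this, expand the product $\prod_i(Ax)_i$. A term that does not come from a permutation omits some $x_j$, and it vanishes because $\E\overline{x_j}=0$. If $\|A\|\le1$, then $\sum_i|(Ax)_i|^2\le n$, so the product in \eqref{eq:glynn} has modulus at most $1$ by the AM--GM inequality. This product has degree $2n$, so Theorem~\ref{thm:ptf} does not apply to it directly.

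\subsection{Matrices with large permanent}

We first show that only matrices close to a permutation matrix matter. Stability results of this type were proved by Aaronson and Nguyen~\cite{AN} and by Berkowitz and Devlin~\cite{BD}, and like the latter we combine \eqref{eq:glynn} with concentration of measure. We need an exponent that is linear in the defect
\[D(A)=\sum_{i=1}^n\Big(1-\max_j|a_{ij}|^2\Big).\]

\begin{lemma}\label{lem:stability}
There are absolute constants $C,c>0$ such that $|\per A|\le Ce^{-cD(A)}$ whenever $\|A\|\le1$.
\end{lemma}

\begin{proof}
Let the $x_j$ be independent and uniform on the unit circle, and let $A'=(I-A^*A)^{1/2}$. Let $g(x)$ be the Euclidean norm of the vector obtained by concatenating $(|(Ax)_i|-1)_{i\le n}$ and $A'x$. We have $|Av|^2+|A'v|^2=|v|^2$ for all $v$. It follows that $g$ is $1$-Lipschitz and, since $|x|^2=n$, that
\[g(x)^2=2\sum_{i=1}^n\big(1-|(Ax)_i|\big).\]
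By \eqref{eq:glynn} and the inequality $t\le e^{t-1}$, we have $|\per A|\le\E e^{-g^2/2}$.

We can realize $x_j$ as $e(\Psi(\xi_j))$, where the $\xi_j$ are independent standard Gaussians and $\Psi$ is their distribution function. This map is $3$-Lipschitz. By Theorem~\ref{thm:standard}(a),
\[|\per A|\le e^{-(\E g)^2/8}+\mb{P}[g\le\E g/2]\le2e^{-(\E g)^2/72},\qquad(\E g)^2\ge\E g^2-9.\]
It remains to show that $\E g^2\ge D(A)/204$, and we do this one row at a time.

Let $u=\sum_ja_jx_j$, where $(a_j)$ is a row of $A$. Let $s=\sum_j|a_j|^2\le1$ and $m=\max_j|a_j|^2$. The monomials $x_j\overline{x_l}$ with $j\ne l$ are orthonormal, so
\[\sigma^2:=\Var|u|^2=2\sum_{j<l}|a_j|^2|a_l|^2\ge s(s-m),\qquad\E|u|^4=s^2+\sigma^2\le2.\]
Let $u'$ be an independent copy of $u$ and let $V=|u|^2-|u'|^2$, so that $\E V^2=2\sigma^2$. Multiplying all the underlying variables by independent uniform signs does not change the law of $V$. Conditionally on the original variables, $V$ is then a quadratic polynomial in the signs with second moment at most $4\sigma^2$. By Theorem~\ref{thm:standard}(b), $\|V\|_4^2\le36\sigma^2$. H\"older's inequality, applied to $V^2=(|u|-|u'|)\cdot V\cdot(|u|+|u'|)$, gives
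\[4\sigma^4=(\E V^2)^2\le2\Var|u|\cdot36\sigma^2\cdot4\sqrt2.\]
Hence $\Var|u|\ge\sigma^2/102$, and
\[2(1-\E|u|)\ge1-(\E|u|)^2=1-s+\Var|u|\ge1-s+\frac{s(s-m)}{102}\ge\frac{1-m}{204}.\]
The last step follows by considering the cases $s\ge1/2$ and $s<1/2$ separately. Summing over the rows completes the proof.
\end{proof}

\subsection{Reduction to cubic statistics}

\begin{proof}[Proof of Theorem~\ref{thm:permanent}]
Let $\kappa=\lceil\log(2/\eps)\rceil$. Below, $c,C_1,C_2,\dots$ are positive absolute constants. By Lemma~\ref{lem:stability}, we may output $0$ if $D(A)\ge C_1\kappa$. Assume from now on that $D(A)<C_1\kappa$.

\textbf{Step 1: Normalization.} Every row and every column of $A$ has norm at most $1$. The entries with $|a_{ij}|^2>1/2$ therefore lie in distinct rows and columns, and we may permute the columns so that they are all on the diagonal. A row with no such entry contributes at least $1/2$ to $D(A)$. Hence
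\[\sum_i(1-|a_{ii}|)\le\sum_i(1-|a_{ii}|^2)\le2D(A).\]
Multiply each row by a rational point of the unit circle, chosen so that afterwards $|a_{ii}-|a_{ii}||\le1/n$. This preserves $\|A\|$ and multiplies the permanent by a known unimodular factor. Let $E=A-I$ and $T=2C_1\kappa+1$. Since $\|A\|_F^2\le n$, we have
\begin{equation}\label{eq:E}
\|E\|\le2,\qquad|\tr E|\le T,\qquad\|E\|_F^2\le-2\Re\tr E\le2T.
\end{equation}

Let $x$ be uniform on $\{\pm1\}^n$, and set
\[y_i=x_i(Ex)_i,\qquad R=\sum_i|y_i|^2=x^TE^*Ex.\]
Then $x_i(Ax)_i=1+y_i$, so \eqref{eq:glynn} becomes
\begin{equation}\label{eq:glynn2}
\per A=\E\prod_i(1+y_i),\qquad\text{where}\quad\prod_i|1+y_i|\le1.
\end{equation}
From $\sum_i|1+y_i|^2\le n$ we get $\Re\sum_iy_i\le0$. Also $\sum_iy_i=x^TEx$. By \eqref{eq:E} and Theorem~\ref{thm:standard}(c), applied to $E^*E$ and to $E$,
\begin{equation}\label{eq:tails}
\mb{P}[R>t]\le4e^{-ct}\quad\text{and}\quad\mb{P}\Big[\Big|\sum_iy_i\Big|>t\Big]\le4e^{-ct}\qquad\text{for all }t\ge4T.
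\end{equation}

\textbf{Step 2: Writing the product as an exponential.} Let $z=2e^{i\phi}$, where $\phi$ has density $(1+\cos\phi)/(2\pi)$ on $[0,2\pi)$. Then $\E z=1$ and $\E z^j=0$ for all $j\ge2$. Consequently
\[\E e^{zy}=1+y\qquad\text{for every }y\in\mb{C}.\]
Let $z_1,\dots,z_n$ be independent copies of $z$, independent of $x$, and let
\[S=\sum_iz_iy_i=\sum_{i,j}E_{ij}z_ix_ix_j.\]
Then $\E[e^S\mid x]=\prod_i(1+y_i)$.

Given $x$, the real and imaginary parts of $z_iy_i$ lie in intervals of length $4|y_i|$, and $\E[S\mid x]=\sum_iy_i$. By Theorem~\ref{thm:standard}(d) and the bound $\Re\sum_iy_i\le0$,
\begin{equation}\label{eq:conditional}
\E\big[|e^S|^2\mid x\big]\le e^{8R},\qquad\mb{P}\Big[\Big|S-\sum_iy_i\Big|>t\;\Big|\;x\Big]\le4e^{-t^2/(16R)}.
\end{equation}

\textbf{Step 3: Truncation.} For $K>0$ and $w\in\mb{C}$, let $\chi_K(w)=\min(1,\max(0,K+1-|w|))$. Let $K=C_2\kappa\ge4T$ and $K'=C_3\kappa\ge2K+1$, and define
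\[\Phi(R,S)=\chi_K(R)\,\chi_{K'}(S)\,e^S.\]
By \eqref{eq:glynn2} and \eqref{eq:tails},
\[\big|\per A-\E[\chi_K(R)e^S]\big|=\Big|\E\Big[(1-\chi_K(R))\prod_i(1+y_i)\Big]\Big|\le\mb{P}[R>K]\le4e^{-cK}.\]
We choose $C_2$ so that this is at most $\eps/8$. Next, by the Cauchy--Schwarz inequality, \eqref{eq:tails}, and \eqref{eq:conditional},
\begin{align*}
\big|\E[\chi_K(R)e^S]-\E\,\Phi(R,S)\big|
&\le\E\big[\chi_K(R)^2|e^S|^2\big]^{1/2}\,\mb{P}\big[R\le K+1,\ |S|>K'\big]^{1/2}\\
&\le e^{4(K+1)}\big(4e^{-cK'/2}+4e^{-K'/64}\big)^{1/2}.
\end{align*}
We choose $C_3$ so that this is also at most $\eps/8$. Thus $|\per A-\E\,\Phi(R,S)|\le\eps/4$.

\textbf{Step 4: Computation.} As a function of the three real variables $R$, $\Re S$, and $\Im S$, the function $\Phi$ satisfies the hypotheses of Corollary~\ref{cor:lipschitz} with $\Xi=3e^{K'+1}=\eps^{-O(1)}$.

To apply the corollary, we replace each $z_i$ by a variable $z_i'$ with $O(1/\beta)$ rational values and rational probabilities, coupled to $z_i$ so that $|z_i-z_i'|\le\beta$ except with probability $\beta$. Since $|y_i|\le2\sqrt n$, this changes $S$ by at most $2n^{3/2}\beta$, except with probability $n\beta$. It therefore changes $\E\,\Phi(R,S)$ by at most $4\Xi n^{3/2}\beta$. We take $\beta=\eps/(16\Xi n^{3/2})$, so that the change is at most $\eps/4$.

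Now $R$, $\Re S$, and $\Im S$ are sums of order $3$ in the independent variables $x_1,\dots,x_n,z_1',\dots,z_n'$, and their descriptions have length $(L/\eps)^{O(1)}$. Corollary~\ref{cor:lipschitz} approximates $\E\,\Phi(R,S)$ to within $\eps/4$ in time $(L/\eps)^{O(1)}$.
\end{proof}

\section{Matchings and independent sets of a given size}\label{sec:gibbs}

In view of Proposition~\ref{prop:inversion}, it is enough to approximate the characteristic function of the hard-core model when each vertex has its own arbitrary frequency. The proof below follows the division into low and high frequencies in~\cite{JPSS}, whose high-frequency bound goes back to Dobrushin and Tirozzi~\cite{DT}. The difference is that we make this division vertex by vertex.

\begin{lemma}\label{lem:gibbs-char}
Let $(\mathcal H,\Lambda)$ be admissible. There is a deterministic algorithm which, on input $H\in\mathcal H$, $\lam\in(0,\Lambda]$, $\theta\in\mb{Q}^{V(H)}$, and $\eta\in(0,1/2)$, outputs an $\eta$-additive approximation to $\E_\lam e(\theta(I))$ in time $(L/\eta)^{O_{\Delta,\Lambda}(1)}$.
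\end{lemma}

\begin{proof}
Let $\rho$ be as in Theorem~\ref{thm:zerofree}, and let $z_v=\lam e(\theta_v)$. The quantity we want is $Z_H(z)/Z_H(\lam)$.

\textbf{Case I: $\lam\le\rho/2$.} Theorem~\ref{thm:barvinok} with $s=0$ gives $(\eta/4)$-relative approximations to the numerator and the denominator. This suffices because $|Z_H(z)|\le Z_H(\lam)$.

\textbf{Case II: $\lam>\rho/2$.} Fix a rational constant $0<\rho'\le\rho/(4\pi\Lambda)$. Let $U$ be the set of vertices $v$ for which $\theta_v$ is at distance more than $\rho'$ from $\mb{Z}$. Then $|z_v-\lam|\le\rho/2$ for all $v\notin U$. We claim that
\begin{equation}\label{eq:rough}
|\E_\lam e(\theta(I))|\le e^{-c|U|}\qquad\text{for some }c=c(\Delta,\Lambda)>0.
\end{equation}

To see this, greedily choose $U'\subseteq U$ with $|U'|=\Omega_\Delta(|U|)$ whose vertices are at pairwise distance at least $4$. The closed neighborhoods $N[v]$ for $v\in U'$ are then disjoint and have no edges between them. Conditionally on the part of $I$ outside these neighborhoods, the sets $I\cap N[v]$ are independent. Each neighborhood has at most $2\Delta$ vertices, so $I\cap N[v]$ equals each of $\emptyset$ and $\{v\}$ with conditional probability at least
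\[a=\min(1,\rho/2)\,(1+\Lambda)^{-2\Delta}.\]
The conditional expectation of $e(\theta(I\cap N[v]))$ therefore has modulus at most
\[1-2a+a|1+e(\theta_v)|\le1-2a(1-\cos\pi\rho').\]
Multiplying over $v\in U'$ proves \eqref{eq:rough}.

If $|U|\ge c^{-1}\log(1/\eta)$, we may thus output $0$. Otherwise $2^{|U|}=\eta^{-O_{\Delta,\Lambda}(1)}$, and we sum over the possible values $J$ of $I\cap U$. Let $H_J$ be obtained from $H$ by deleting $U$ and all neighbors of $J$. Then
\[Z_H(z)=\sum_{\substack{J\subseteq U\\J\text{ independent}}}\lam^{|J|}e(\theta(J))\,Z_{H_J}(z),\qquad\sum_J\lam^{|J|}|Z_{H_J}(z)|\le Z_H(\lam).\]
All the activities on $H_J$ are within $\rho/2$ of $\lam$. By Theorem~\ref{thm:barvinok}, we can compute $(\eta/4)$-relative approximations to every $Z_{H_J}(z)$ and to $Z_H(\lam)$. By the inequality above, these give an $\eta$-additive approximation to the ratio.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
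Let $H$, $k_0$, and $c$ be as in Theorem~\ref{thm:jpss}. If $k<k_0$, we enumerate all independent sets of $H$ of size $k$. Otherwise we find the fugacity $\lam$ given by that theorem. Draw $I$ from the hard-core model on $H$ at fugacity $\lam$, and let
\[Y=\big(|I|-k,\ k-|I|,\ w_1(I)-t_1,\ \dots,\ w_r(I)-t_r\big)\in\mb{Z}^{r+2}.\]
The coordinates of $Y$ are affine functions of the indicator vector of $I$, and they are bounded by $2^{O(L)}$. Lemma~\ref{lem:gibbs-char} therefore provides the oracle required by Proposition~\ref{prop:inversion}. We use it to approximate
\[p=\mb{P}_\lam[|I|=k]\qquad\text{and}\qquad p'=\mb{P}_\lam[|I|=k,\ w_1(I)\ge t_1,\dots,w_r(I)\ge t_r],\]
each to within $\eps c/(4\sqrt n)$, in time $(L/\eps)^{O_{\Delta,\delta,r}(1)}$.

Conditionally on $|I|=k$, the set $I$ is uniform among the independent sets of $H$ of size $k$. The probability in the theorem is thus $p'/p$. Since $p\ge c/\sqrt n$ and $p'\le p$, the ratio of our two approximations is within $\eps$ of it.
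\end{proof}

\end{document}
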